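\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\sumstar}{\sideset{}{^*}\sum}
\newcommand{\sumb}{\sideset{}{^\flat}\sum}
\newcommand{\LL}{\mathcal L}
\newcommand{\M}{\mathcal M}
\newcommand{\E}{\mathcal E}
\newcommand{\R}{\mathbb R}
\newcommand{\tf}{\mathfrak t}
\newcommand{\eps}{\varepsilon}
\newcommand{\tRe}{\operatorname{Re}}
\newcommand{\tIm}{\operatorname{Im}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}

\begin{document}
\title[The eighth moment at and near the central point]
{The eighth moment of Dirichlet $L$-functions at and near the central point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
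We study the eighth moment of Dirichlet $L$-functions over even primitive
characters of conductor about $Q$. We show unconditionally that at the central
point, with no average on the critical line, it is within one per cent of the
conjectured main term for all large $Q$. We also prove the conjectured
asymptotic formula after averaging over an interval of any length $H\le 1$ with
$H\log Q\to\infty$. The known formula required an interval of fixed length.
\end{abstract}
\maketitle

\section{Introduction}

The moments of a family of $L$-functions are predicted very precisely by the
conjectures of Conrey, Farmer, Keating, Rubinstein and Snaith \cite{CFKRS}, but
few cases are theorems. For Dirichlet $L$-functions to a single modulus one can
go as far as the fourth moment (see Young \cite{Young}). More is possible when
the modulus varies. Huxley \cite{Huxley} used the large sieve to bound the sixth
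and eighth moments over all conductors $q\le Q$ by the conjectured order of
magnitude.

After a further average over a segment of the critical line of length about $1$,
Conrey, Iwaniec and Soundararajan \cite{CIS} evaluated the sixth moment. The
corresponding eighth moment was evaluated by Chandee and Li \cite{CL} under GRH,
and by Chandee, Li, Matom\"aki and Radziwi{\l\l} \cite{CLMR} unconditionally,
with error term $O(Q^2(\log Q)^{15+\eps})$. The latter authors removed the
$t$-average from the sixth moment in \cite{CLMR6}; see \cite{ChenLin, LLL} for
related moments at the central point. Removing it from the eighth moment is
raised as a challenge in \cite{CLMR}. To our knowledge, nothing beyond the order
of magnitude was known there.

We need some notation. For an even primitive character $\chi$ modulo $q$, the function
\[
\Lambda(\tfrac12+s,\chi):=(q/\pi)^{s/2}\,\Gamma(\tfrac14+\tfrac s2)L(\tfrac12+s,\chi)
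\]
satisfies $\Lambda(\frac12+s,\chi)=\epsilon_\chi\Lambda(\frac12-s,\overline\chi)$
with $|\epsilon_\chi|=1$. A sum over these characters is marked by $\flat$, and
their number is $\phi^\flat(q)$. Put
\[
a_4:=\prod_p\Big(1-\frac1p\Big)^9\Big(1+\frac9p+\frac9{p^2}+\frac1{p^3}\Big),\qquad
\mathcal B_q:=\prod_{p\mid q}\Big(1-\frac1p\Big)^{-7}\Big(1+\frac9p+\frac9{p^2}+\frac1{p^3}\Big).
\]
Fix $T_0>0$ and a smooth function $\Psi\ge0$, supported in $[1,2]$ and not
identically zero. The moment and its conjectured leading term are
\[
\M(t):=\sum_q\Psi\Big(\frac qQ\Big)\sumb_{\chi\bmod q}|L(\tfrac12+it,\chi)|^8,\qquad
\M_0:=24024\,a_4\sum_q\Psi\Big(\frac qQ\Big)\frac{\phi^\flat(q)}{\mathcal B_q}\frac{(\log q)^{16}}{16!}.
\]
Here $\M_0\asymp Q^2(\log Q)^{16}$. Our first result involves no average over $t$.

\begin{thm}\label{thm:point}
If $Q$ is large enough in terms of $\Psi$ and $T_0$, then for every $|t|\le T_0$,
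and in particular for $t=0$,
\[
\frac{109}{110}\,\M_0\le \M(t)\le\frac{111}{110}\,\M_0 .
\]
\end{thm}

The second result recovers the exact asymptotic once $t$ is averaged over
slightly more than the mean spacing of the zeros. Let $P_q(t)$ be the full
prediction of \cite{CFKRS} for the mean of $|L(\frac12+it,\chi)|^8$ modulo $q$.
It is defined in Section~\ref{sec:notation}.

\begin{thm}\label{thm:window}
Let $\eps>0$ and let $w$ be a Schwartz function. Uniformly for $|t_0|\le T_0$ and
$1/\log Q\le H\le1$,
\[
\frac1H\int_{-\infty}^\infty w\Big(\frac{t-t_0}H\Big)
\Big(\M(t)-\sum_q\Psi\Big(\frac qQ\Big)\phi^\flat(q)P_q(t)\Big)dt
\ll Q^2\big(H^{-16}+(\log Q)^\eps\big).
\]
In particular, if $H\le 1$ and $H\log Q\to\infty$, then
$H^{-1}\int_{t_0}^{t_0+H}\M(t)\,dt\sim\M_0$.
\end{thm}

\begin{rem}
By \eqref{eq:leading} below, the choice $H=1$, $t_0=0$,
$w(t)=|\Gamma(\frac14+\frac{it}2)|^8$ recovers the formula of
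\cite[Theorem 1.1]{CLMR}. The error term obtained there remains valid down to
$H=(\log Q)^{-15/16}$.
\end{rem}

\begin{rem}
We do not prove the conjecture $\M(0)\sim\M_0$. What is missing is cancellation,
beyond the large sieve bound, in sums of hyper-Kloosterman sums
$\mathrm{Kl}_4(n_1\cdots n_8;q)$, for instance when every $n_j$ has size
$Q^{1/2-\delta}$. Theorem~\ref{thm:point} shows that all such ranges together
affect the moment by less than one per cent.
\end{rem}

\section{A sketch of the proof}

This section is heuristic and is not used later. Write $|L|^8=Z^8$, where $Z$ is
the real-valued Hardy function. Split each of the eight factors into pieces with
$n_j\approx\sqrt q\,e^{y_j}$. By the functional equation, the piece at $y$ is the
conjugate of the piece at $-y$. Let $a$ be the sum of the four largest $y_j$ and
$b$ the sum of the other four. Using the functional equation on the four longest
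pieces cancels the root number, and leaves Dirichlet polynomials of lengths
$q^2e^{-a}$ and $q^2e^{b}$. When $b<0<a$ both are shorter than $Q^2$, so the
complementary divisor method applies. We call these the \emph{accessible} ranges.

We use only weights in the image of $D=\prod_{i<j}(\partial_i-\partial_j)$. Their
Mellin transforms contain a Vandermonde factor, which has two effects. First,
principal characters become error terms, so no off-diagonal main term has to be
computed. Second, a box of side $R$ in $y$-space contributes only $O(Q^2R^{16})$.
A $t$-average of length $H$ forces $a+b\ll1/H$, which confines the inaccessible
ranges to a box of side $O(1/H)$. This gives Theorem~\ref{thm:window}.

For Theorem~\ref{thm:point} we write $Z^4\approx2\tRe U(F)$. Here $U$ is
asymptotically an isometry on an $L^2$ space in four variables, and $F$ is a
multiple of the Vandermonde determinant. The mean of $2|U(F)|^2$ is the whole
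conjectured main term. The mean of $U(f)U(g)$ is a bilinear form of norm at most
$1$, and our results in the accessible ranges show that it is triangular. The
maximum principle then bounds its value at $(F,F)$ by an explicit integral, which
is small because $F$ has little mass where the form can be non-zero.

The complementary divisor method is due to \cite{CIS}. From \cite{CLMR} we take
the treatment of the large divisors $a$ in Section~\ref{sec:split} and the use of
decay in $u-v$ in Section~\ref{sec:comp}. Functional equations are applied to
individual factors in \cite{Young, CLMR6}. The off-diagonal main terms that we
avoid are computed in general, under the generalized Lindel\"of hypothesis, in
\cite{BT}. Our weights imitate the Jacobi--Trudi formula for Schur functions,
which were used for moments of random matrices by Bump and Gamburd \cite{BG} and
over function fields in \cite{KRRR, Sawin}.

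\section{Large sieve and mean square estimates}

\subsection{Notation and the predicted main term}\label{sec:notation}
Throughout, $Q$ is large, $\LL=\log Q$, $\tf=2+|t|$, and
\[
\av X:=\sum_q\Psi(q/Q)\sumb_{\chi\bmod q}X(\chi).
\]
The numbers $A,J$ are arbitrarily large and fixed. The letter $C$ is a constant
that may change from line to line. It and the implied constants may depend on
fixed parameters and test functions, but not on $Q,q,t,H$.

For a vector $y$ of length $d$ we write $\Sigma y$ for the sum of its coordinates.
A scalar added to a vector is added to each coordinate. Put
\[
\Delta(y)=\prod_{i<j}(y_i-y_j),\qquad D=\prod_{i<j}(\partial_i-\partial_j),\qquad
c_d=D\Delta=1!\,2!\cdots d!.
\]
The operator $D$ commutes with multiplication by any smooth function of $\Sigma y$.
We normalize the Fourier transform by
$\Phi(y)=\int\widehat\Phi(\xi)e^{-i\xi\cdot y}d\xi$. Then
$\widehat{D\Phi}=-\Delta\widehat\Phi$ if $d=4$, and
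$\widehat{D\Phi}=\Delta\widehat\Phi$ if $d=8$.

A \emph{bump of scale} $\ell\ge1$ is a smooth function $\Phi$, supported in a cube
of side $O(\ell)$, with $\partial^\alpha\Phi\ll_\alpha\ell^{-|\alpha|}$. It satisfies
$\widehat\Phi(\xi)\ll_A\ell^d(1+\ell|\xi|)^{-A}$. We fix a smooth even function
$\omega:\R\to[0,1]$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$, and for
vectors we put $\omega(y)=\prod_j\omega(y_j)$.

Let $\gamma(u)=\pi^{-iu/2}\Gamma(\frac14+\frac{iu}2)/|\Gamma(\frac14+\frac{iu}2)|$
for real $u$. By the functional equation, the Hardy function
\begin{equation}\label{eq:Z}
Z(u):=\big(\epsilon_\chi^{-1/2}q^{iu/2}\gamma(u)\big)^{\pm1}L(\tfrac12\pm iu,\chi^{\pm1})
\end{equation}
is real and does not depend on the sign. Here $\chi^{-1}$ means $\overline\chi$.
For $d\in\{4,8\}$ and $\Phi\in C_c^\infty(\R^d)$, define
\[
Z_t[\Phi]:=\int_{\R^d}\widehat\Phi(\xi)\prod_{j=1}^dZ(t+\xi_j)\,d\xi .
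\]
This is unchanged when the variables of $\Phi$ are permuted.

For $s,z\in\mathbb C^4$ let $\sigma_s(n)=\sum_{n_1n_2n_3n_4=n}\prod_jn_j^{-s_j}$ and
\[
\mathcal Z_q(s,z)=\sum_{(n,q)=1}\frac{\sigma_s(n)\sigma_z(n)}n,\qquad
\mathcal R_q(s,z)=\mathcal Z_q(s,z)\prod_{i,j}(s_i+z_j).
\]
The series is $\prod_{i,j}\zeta(1+s_i+z_j)$ times an Euler product which converges
absolutely when all real parts exceed $-1/4$. The factor of this product at
$p\mid q$ is $\prod_{i,j}(1-p^{-1-s_i-z_j})$. So $\mathcal R_q$ is holomorphic in
that region, and $\mathcal R_q(0,0)=a_4/\mathcal B_q$. For real parts in $[0,1]$,
\begin{equation}\label{eq:Rbound}
\mathcal R_q\ll\Big(\frac q{\phi(q)}\Big)^{16}(1+|s|+|z|)^{32},\qquad
\partial^\alpha\mathcal R_q\ll_\alpha(\log\log20q)^{C_\alpha}(1+|s|+|z|)^{32}.
\end{equation}
The second bound follows from Cauchy's formula with radius $1/(10\log\log20q)$.

For $\nu\in\{\pm1\}^d$ put $\gamma_\nu(\xi)=\prod_j\gamma(\xi_j)^{\nu_j}$. To a
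four-element set $I\subset\{1,\dots,8\}$ we attach the vector $\nu=\nu^I$ which is
$1$ on $I$ and $-1$ on its complement $I^c$. The recipe of \cite{CFKRS} predicts
that the mean of $\prod_{j\le 8}Z(\xi_j)$ modulo $q$ is
\[
\mathcal P_q(\xi):=\sum_Iq^{i\nu\cdot\xi/2}\gamma_\nu(\xi)\mathcal Z_q(i\xi_I,-i\xi_{I^c}).
\]
We have
\begin{equation}\label{eq:K}
\Delta(\xi)\mathcal P_q(\xi)=\sum_Iq^{i\nu\cdot\xi/2}K_I(\xi),\qquad
K_I(\xi)=\pm\gamma_\nu(\xi)\Delta(\xi_I)\Delta(\xi_{I^c})\mathcal R_q(i\xi_I,-i\xi_{I^c}).
\end{equation}
This sum is antisymmetric, and it is holomorphic and of polynomial growth in a
tube around $\R^8$. Hence $\mathcal P_q$ is holomorphic and of polynomial growth in
a smaller tube, and we set $P_q(t):=\mathcal P_q(t,\dots,t)$.

Apply $c_8^{-1}D$, which has order $28$, to \eqref{eq:K} at $(t,\dots,t)$, where
each $K_I$ vanishes to order $12$. With \eqref{eq:Rbound} this shows that $P_q(t)$
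is an absolute constant times $\mathcal R_q(0,0)(\log q)^{16}$, up to
$O(\tf^C\LL^{15+\eps})$. The constant is $24024/16!$ (see \cite{CFKRS}), so
\begin{equation}\label{eq:leading}
\av{P_q(t)}=\M_0+O(Q^2\tf^C\LL^{15+\eps}).
\end{equation}
Finally, for $\Phi\in C_c^\infty(\R^8)$ put
\[
\mathcal P_t[\Phi]:=\int\widehat\Phi(\xi)\mathcal P_q(t+\xi)\,d\xi,\qquad
\E_t[\Phi]:=\av{Z_t[\Phi]-\mathcal P_t[\Phi]}.
\]

\subsection{Mean square estimates}
We quote three results. The large sieve \cite[Theorem 7.13]{IK}, applied to
$n\le Q^2$ and to dyadic ranges beyond, gives
\begin{equation}\label{eq:LS}
\Big\langle\Big|\sum_nc(n)\chi(n)\Big|^2\Big\rangle\ll Q^2\sum_n\Big(1+\frac n{Q^2}\Big)^2|c(n)|^2 .
\end{equation}
By \cite[Theorem 7.34]{IK},
\begin{equation}\label{eq:pointwise}
\av{|L(\tfrac12+it,\chi)|^8}\ll Q^2\LL^{17}\tf^C .
\end{equation}
By \cite[Proposition 3.2]{CLMR}, for $R,T\ge1$,
\begin{equation}\label{eq:hybrid}
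\sum_{r\le R}\ \sum_{\chi\bmod r}\int_{-T}^T|L(\tfrac12+iu,\chi)|^8du\ll R^2T^2(\log3RT)^{16}.
\end{equation}

For a Schwartz function $k$ on $\R^4$ let
$b_k(n)=\int k(\xi)\Delta(\xi)\sigma_{i\xi}(n)\,d\xi$. We write $\log\mathbf n$ for
the vector $(\log n_j)_j$.

\begin{lem}\label{lem:cauchy}
\textup{(i)} With an absolute implied constant,
\[
\sum_n\frac{|b_k(n)|^2}n\ll\int|k(\xi)|^2(1+|\xi|)^{100}d\xi.
\]
\textup{(ii)} Let $f$ be a fixed smooth function with compact support in
$x_1>x_2>x_3>x_4>0$. Then for $q\le2Q$,
\[
\sum_{(n,q)=1}\frac1n\Big|\sum_{n_1n_2n_3n_4=n}(Df)\Big(\frac{\log\mathbf n}\LL\Big)\Big|^2
=\LL^{16}\Big(\frac{a_4}{\mathcal B_q}\|f\|_2^2+O(\LL^{-1/2})\Big).
\]
\end{lem}

\begin{proof}
Cauchy's determinant formula gives, for $0<\delta\le1$,
\begin{equation}\label{eq:det}
\sum_{(n,q)=1}\frac{|b_k(n)|^2}{n^{1+\delta}}
=\iint k(\xi)\overline{k(\xi')}\det\Big(\frac1{\delta+i\xi_j-i\xi'_l}\Big)_{j,l}
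\mathcal R_q(\delta+i\xi,-i\xi')\,d\xi\,d\xi'.
\end{equation}
The entries of the determinant are $\int_0^\infty e^{-(\delta+i\xi_j-i\xi'_l)x}dx$.
So for Schwartz functions $g_1,g_2$,
\begin{equation}\label{eq:planch}
\iint\widehat g_1(\xi)\overline{\widehat g_2(\xi')}\det(\cdots)\,d\xi\,d\xi'
=\sum_{\pi\in S_4}\operatorname{sgn}(\pi)\int_{[0,\infty)^4}g_1(x)\overline{g_2(\pi x)}e^{-\delta\Sigma x}dx .
\end{equation}
This is $\ll\|\widehat g_1\|_2\|\widehat g_2\|_2$, uniformly in $\delta$.

For (i) take $q=1$. By \eqref{eq:Rbound}, the Fourier transform of
\[
\mathcal R_1(\delta+i\xi,-i\xi')(1+|\xi|^2)^{-25}(1+|\xi'|^2)^{-25}
\]
has $L^1$ norm $O(1)$. Fourier inversion therefore separates $\xi$ from $\xi'$ in
\eqref{eq:det}. We apply the bound for \eqref{eq:planch} and let $\delta\to0$.

For (ii) take $\delta=1/\LL$ and $k=\widehat g$, where
$g(x)=f(x/\LL)e^{\delta\Sigma x/2}$. The sum in (ii) is then $\LL^{12}$ times
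\eqref{eq:det}. The determinant is $O(\LL^4)$ and $g$ is a bump of scale $\LL$. So
by \eqref{eq:Rbound}, replacing $\mathcal R_q$ by $\mathcal R_q(0,0)$ in
\eqref{eq:det} costs $O(\LL^{7/2})$. In \eqref{eq:planch} only the identity
permutation contributes, by the support of $f$, and it gives $\LL^4\|f\|_2^2$.
\end{proof}

The point of the next estimate is that it loses no logarithms.

\begin{prop}\label{prop:L2}
Uniformly in $f\in C_c^\infty(\R^4)$,
\[
\av{|Z_t[Df]|^2}\ll Q^2\tf^C\int|\widehat f(\xi)|^2(1+|\xi|)^Cd\xi .
\]
\end{prop}

\begin{proof}
After translating $\xi$, it suffices to bound the mean square of
$\int k(\xi)\Delta(\xi)\prod_jZ(\xi_j)\,d\xi$ by $O(Q^2\int|k|^2(1+|\xi|)^C)$ for
Schwartz functions $k$. We may take $k$ real. Put
\begin{align*}
G(\xi,s)&=e^{s^2}\prod_{j=1}^4\pi^{-(i\xi_j+s)/2}
\frac{\Gamma(\frac14+\frac{i\xi_j+s}2)}{|\Gamma(\frac14+\frac{i\xi_j}2)|},\\
V(\xi,v)&=\sum_n\frac{\sigma_{i\xi}(n)\chi(n)}{\sqrt n}\,
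\frac{v^{i\Sigma\xi/2}}{2\pi i}\int_{(1)}G(\xi,s)\Big(\frac{v^2}n\Big)^s\frac{ds}s .
\end{align*}
Stirling's formula gives $G\ll(1+|\xi|)^Ce^{-|s|^2/2}$ for $-\frac14\le\tRe s\le1$.
Move the contour in $\int_{(1)}e^{s^2}\prod_j\Lambda(\frac12+i\xi_j+s,\chi)\,ds/s$ to
$\tRe s=-1$ and use the functional equation. This gives
$\prod_jZ(\xi_j)=2\tRe(\epsilon_\chi^{-2}V(\xi,q))$.

So we must bound $\av{|W(q)|^2}$, where $W(v)=\int k(\xi)\Delta(\xi)V(\xi,v)\,d\xi$. Now
\[
|W(q)|^2\ll\int_Q^{2Q}\big(|W(v)|^2+|vW'(v)|^2\big)\frac{dv}v ,
\]
and $vW'(v)$ has the same form as $W(v)$, with $G$ multiplied by $2s+i\Sigma\xi/2$.
It therefore suffices to treat $W(v)$ for a fixed $v\in[Q,2Q]$. We have
$W(v)=\sum_nc(n)\chi(n)n^{-1/2}$, where
\[
c(n)=\frac1{2\pi i}\int_{(1)}\Big(\frac{v^2}n\Big)^sb_{k_s}(n)\frac{ds}s,\qquad
k_s(\xi)=k(\xi)v^{i\Sigma\xi/2}G(\xi,s).
\]
Moving to $\tRe s=-\frac14$ when $n\le Q^2$, we obtain for all $n$
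\[
\Big(1+\frac n{Q^2}\Big)|c(n)|\ll|b_{k_0}(n)|+\int_{(1)}|b_{k_s}(n)||ds|+\int_{(-1/4)}|b_{k_s}(n)||ds|.
\]
The claim follows from \eqref{eq:LS}, Minkowski's inequality and Lemma~\ref{lem:cauchy}(i).
\end{proof}

\section{The functional equation and truncation}

The sign in \eqref{eq:Z} can be chosen separately for each factor.

\begin{lem}\label{lem:expand}
Let $d\in\{4,8\}$, let $\nu\in\{\pm1\}^d$, and let $\Phi$ be a bump of scale $\ell$ on
$\R^d$. Let $p$ be the Taylor polynomial of degree $J-1$ of
$\xi\mapsto\gamma_\nu(t+\xi)$ at $0$, and put $\Phi^\nu=p(i\partial)\Phi$. Then
\[
Z_t[\Phi]=(\epsilon_\chi^{-1}q^{it})^{\Sigma\nu/2}\sum_{n_1,\dots,n_d\ge1}
\Phi^\nu(y(\mathbf n))\prod_j\frac{\chi^{\nu_j}(n_j)}{n_j^{1/2+i\nu_jt}}+X(\chi),
\]
where $y(\mathbf n)_j=\nu_j\log(n_j/\sqrt q)$ and
$\av{|X|^{8/d}}\ll Q^2\LL^{17}\tf^C\ell^{-J}$.
\end{lem}

\begin{proof}
Use \eqref{eq:Z} with sign $\nu_j$ in the $j$th factor, and write
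$\gamma_\nu(t+\xi)=p(\xi)+O(|\xi|^J(\tf+|\xi|)^C)$. The remainder is acceptable by
the inequalities of Minkowski and H\"older and by \eqref{eq:pointwise}. In the other
term, $p\widehat\Phi=\widehat{\Phi^\nu}$ and the integrand is entire. We move to
$\tIm\xi_j=-\nu_j$ and expand the Dirichlet series.
\end{proof}

\begin{lem}\label{lem:trunc}
Let $d\in\{4,8\}$ and fix $0<\delta\le1$.

\textup{(i)} Let $R\ge(\frac12+\delta)\LL$, and let $\Phi$ be a bump of scale $R$ vanishing on
$[-R,R]^d$. Then $\av{|Z_t[\Phi]|^{8/d}}\ll Q^2\tf^CR^{-A}$.

\textup{(ii)} Let $R\ge\LL$, and fix $\Phi\in C_c^\infty(\R^d)$ equal to $1$ on $[-1,1]^d$.
Then
\[
\av{|Z(t)^d-Z_t[\Phi(\cdot/R)]|^{8/d}}\ll Q^2\tf^CR^{-A}.
\]
\end{lem}

\begin{proof}
(i) Split $\Phi$ into $O(1)$ bumps supported in cubes of side $\delta R/2$. For each
non-zero piece, some coordinate $y_j$ has constant sign and satisfies
$|y_j|>\frac12\log2Q$ throughout its cube. Apply Lemma~\ref{lem:expand} with
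$\nu_j=-\operatorname{sgn}y_j$. The sum is empty, because it requires $n_j<1$.

(ii) As $R'\to\infty$ we have $Z_t[\Phi(\cdot/R')]\to Z(t)^d$. Apply (i) to
$\Phi(\cdot/2R')-\Phi(\cdot/R')$ for $R'=R,2R,4R,\dots$ and sum.
\end{proof}

For the predicted main term, \eqref{eq:K} gives
\[
\mathcal P_t[D\Phi]=\sum_I\mathcal K_I[\Phi],\qquad
\mathcal K_I[\Phi]:=\int\widehat\Phi(\xi)q^{i\nu^I\cdot\xi/2}K_I(t+\xi)\,d\xi .
\]

\begin{lem}\label{lem:K}
Let $\Phi$ be a bump of scale $\ell$ on $\R^8$. Then
$\av{|\mathcal K_I[\Phi]|}\ll Q^2\ell^{-12}$. If $q\le 2Q$ and the point
$-\frac12\nu^I\log q$ is outside the support of $\Phi$, then
$\mathcal K_I[\Phi]\ll\LL\,\tf^C\ell^{-J}$.
\end{lem}

\begin{proof}
The first claim follows from
$K_I(t+\xi)\ll(q/\phi(q))^{16}|\xi|^{12}(1+|\xi|)^{32}$. For the second, replace
$K_I(t+\xi)$ by its Taylor polynomial of degree $J-1$ at $\xi=0$, and bound the
remainder by \eqref{eq:Rbound}. The polynomial contributes a combination of
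derivatives of $\Phi$ at $-\frac12\nu^I\log q$, and these vanish.
\end{proof}

\section{Treatment of the off-diagonal terms}

For $f\in C_c^\infty(\R^4)$ put
\[
a_f(n)=\sum_{n_1n_2n_3n_4=n}(Df)(\log\mathbf n),\qquad
S_f(\chi)=\sum_n\frac{a_f(n)\chi(n)}{\sqrt n}.
\]
This section shows that only the diagonal matters for such polynomials.

\begin{prop}\label{prop:ALS}
Let $0<\eps<1$, $X=Q^2\exp(-\LL^\eps)$ and $Y_1Y_2\le Q^{2-\eps}$. For $i=1,2$ let $f_i$
be smooth and supported in a cube of side $O(\LL)$ in $\R^4$, with
$\Sigma x\le\log X$ and $\max_jx_j\le\log Y_i$ on its support. Let $\Psi_0$ be smooth
and supported in $[1,2]$. Suppose that $f_1,f_2,\Psi_0$ and their derivatives of order
at most $40$ are $O(1)$. Then
\[
\sum_q\Psi_0\Big(\frac qQ\Big)\sumb_{\chi\bmod q}S_{f_1}(\chi)\overline{S_{f_2}(\chi)}
=\sum_q\Psi_0\Big(\frac qQ\Big)\phi^\flat(q)\sum_{(n,q)=1}
\frac{a_{f_1}(n)\overline{a_{f_2}(n)}}n+O\Big(\frac{Q^2}{\LL^{A}}\Big).
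\]
\end{prop}

We may assume that $Y_1,Y_2\ge1$, as otherwise all the sums vanish. Put $Y=\sqrt{Y_1Y_2}$.

\subsection{Sums over congruence classes}
For primitive $\chi$, including the character $\mathbf 1$ modulo $1$, let
\[
L^\sharp(\chi,u)=1+\int_{-\infty}^\infty\frac{|L(\frac12+iu+iv,\chi)|}{(1+|v|)^4}\,dv .
\]
Then $L^\sharp(\chi,v)\le(1+|u-v|)^4L^\sharp(\chi,u)$ and $L^\sharp(\mathbf 1,u)\ll1+|u|$.
The next lemma shows that a principal character costs only $Y_i^{1/2}$, rather than
the usual $X^{1/2}$.

\begin{lem}\label{lem:principal}
Let $\chi$ modulo $r$ be induced by the primitive character $\chi^*$ modulo $r^*$. For
integers $k\ge1$ and real $u$,
\[
\sum_m\frac{a_{f_i}(km)\chi(m)}{m^{1/2+iu}}\ll\LL^4\tau(k)^C\tau(r/r^*)^4
\Big(L^\sharp(\chi^*,u)^4+\frac{1_{r^*=1}Y_i^{1/2}}{(1+|u|)^4}\Big).
\]
\end{lem}

\begin{proof}
Let $\widetilde f(s)=\int f_i(x)e^{s\cdot x}dx$. The same transform of $Df_i$ is
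$\Delta(s)\widetilde f(s)$. By partial integration it is
$\ll\LL^4Y_i^{\tRe\Sigma s}\prod_j(1+|s_j|)^{-7}$ for $0\le\tRe s_j\le1$. Our sum equals
\[
\frac1{(2\pi i)^4}\int_{\tRe s_j=1}\Delta(s)\widetilde f(s)\,\Pi(s)
\prod_{j=1}^4L(\tfrac12+iu+s_j,\chi^*)\,ds,
\]
where $\Pi$ is a finite Euler product. For $p^e\,\|\,k$, the expression
$\prod_j(1-p^{-s_j}x)\sum_{l\ge0}\sigma_s(p^{e+l})x^l$ is a polynomial in $x$ of degree
at most $3$, with coefficients $O((e+1)^3)$ when $\tRe s_j\ge0$. Passing from $\chi$ to
$\chi^*$ gives a factor of modulus at most $16$ at each prime dividing $r/r^*$. Hence
$\Pi$ is entire, and $\Pi(s)\ll\tau(k)^C\tau(r/r^*)^4$ for $\tRe s_j\ge0$.

Move the contours one at a time to $\tRe s_j=0$. The fourfold integral gives the first
term. If $r^*=1$ we also cross poles at $s_j=\frac12-iu$. Once a residue has been taken
in one variable, $\Delta(s)$ cancels the poles in the other three. So there are only
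four residue terms. Each is a triple integral on the imaginary axes, bounded by
\[
\ll\LL^4\tau(k)^C\tau(r)^4\,Y_i^{1/2}(1+|u|)^{-7}L^\sharp(\mathbf 1,u)^3. \qedhere
\]
\end{proof}

For positive integers $b,c,\rho$ and real $u,v$, define
\[
\mathcal C^\pm(b,c,\rho;u,v)=\sum_{\substack{(mn,c)=1\\ \rho\mid m\pm n}}
\frac{a_{f_1}(bm)\overline{a_{f_2}(bn)}}{m^{1/2+iu}n^{1/2-iv}} .
\]
Extract $g=(m,\rho)=(n,\rho)$ from $m$ and $n$. Detect the remaining congruence with
characters modulo $\rho/g$, which produces the weight $1/(g\phi(\rho/g))$. Apply
Lemma~\ref{lem:principal}, with $k=bg$, to the product of each character with the
principal character modulo $c$. Grouping by conductor, we obtain
\begin{equation}\label{eq:Cbound}
\mathcal C^\pm(b,c,\rho;u,v)\ll\LL^8\tau(b)^C\tau(c)^C(1+|u-v|)^{16}\,\mathcal G(\rho,u),
\end{equation}
where
\[
\mathcal G(\rho,u)=\sum_{kr=\rho}\frac{\tau(k)^C}{\phi(k)\phi(r)}
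\sumstar_{\chi\bmod r}\big(L^\sharp(\chi,u)^8+1_{r=1}Y\big)
\]
and the star restricts to primitive characters. H\"older's inequality and
\eqref{eq:hybrid} give, for $R,T\ge1$,
\begin{equation}\label{eq:Gmean}
\sum_{\rho\le R}\frac1T\int_{-T}^T\mathcal G(\rho,u)\,du\ll(RT+Y)(\log3RT)^C .
\end{equation}
Note also that $\mathcal G(\rho,0)\ll\int_{-1}^1\mathcal G(\rho,u)\,du$.

\subsection{Splitting the sum}\label{sec:split}
Orthogonality and M\"obius inversion give, for $(mn,q)=1$,
\[
\sumb_{\chi\bmod q}\chi(m)\overline\chi(n)=\frac12\sum_\pm\sum_{\substack{dr=q\\ r\mid m\pm n}}\mu(d)\phi(r).
\]
When $r\mid m\pm n$, we have
\[
\phi(r)1_{(r,mn)=1}=r\prod_{p\mid r}\Big(1-1_{p\mid m}-\frac{1_{p\nmid m}}p\Big)
=\sum_{abl=r}\mu(ab)\,bl\,1_{b\mid(m,n)}1_{(a,mn)=1}.
\]
Put $\Psi_1(x)=x\Psi_0(x)$. The left side in Proposition~\ref{prop:ALS} is therefore
\begin{equation}\label{eq:split}
\frac Q2\sum_{\substack{a,b,d\\(b,d)=1}}\frac{\mu(ab)\mu(d)}{abd}\sum_\pm\sum_l
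\Psi_1\Big(\frac{abdl}Q\Big)\mathcal C^\pm(b,ad,al;0,0).
\end{equation}

Let $E=\exp(\LL^\eps/3)$ and $\eta=\eps/10$. By \eqref{eq:Cbound}, the terms with
$abd>E$ contribute
\[
\ll Q\LL^8E^{-\eta}\sum_{bd\le2Q}(bd)^{-1+2\eta}\sum_{\rho\le2Q/(bd)}\mathcal G(\rho,0)
\prod_{p\mid\rho}(1+p^{-1+2\eta}).
\]
Since $\rho$ has $O(\LL)$ prime factors, the product is at most $\exp(O(\LL^{2\eta}))$.
By \eqref{eq:Gmean} the contribution is
\[
\ll E^{-\eta}\exp(O(\LL^{2\eta}))(Q^2+Q^{1+2\eta}Y)\ll Q^2\LL^{-A}.
\]

Call a term of \eqref{eq:split} \emph{diagonal} if it has the minus sign and $m=n$. Since
$a_{f_i}\ll\tau_4$, the diagonal terms with $abd>E$ contribute $O(Q^2\LL^{16}E^{-1/2})$.
So the diagonal terms with $abd\le E$ may be completed to all $a,b,d$. They then give
the main term of the proposition with $\frac12(\mu*\phi)(q)$ in place of $\phi^\flat(q)$.
These two quantities differ by $O(1)$, which costs $O(Q\LL^{16})$.

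\subsection{The complementary divisor}\label{sec:comp}
It remains to bound the non-diagonal terms with $abd\le E$. Write $|m\pm n|=alh$. For
given $a,b,d$ and sign, the sum over $l,m,n$ becomes
\begin{equation}\label{eq:switched}
\sum_{h\ge1}\ \sum_{\substack{(mn,ad)=1\\ ah\mid m\pm n}}
\frac{a_{f_1}(bm)\overline{a_{f_2}(bn)}}{\sqrt{mn}}\,\Psi_1\Big(\frac{bd|m\pm n|}{hQ}\Big).
\end{equation}
The support of $\Psi_1$ excludes the diagonal. We have $m,n\le X/b$ and $h\le2dX/Q$.

Split into $O(\LL^3)$ pieces with $H_1\le h<2H_1$, $m\asymp M$ and $n\asymp N$, using a
smooth partition of unity in $m$ and $n$. In the variables $x=\log(m/M)$ and
$y=\log(n/N)$, the weight is
\[
W(x,y)=\omega_0(x)\omega_0(y)\Psi_1\Big(\frac{bd|Me^x\pm Ne^y|}{hQ}\Big)
\]
with a fixed $\omega_0\in C_c^\infty(\R)$. Put $T=1+bd\max(M,N)/(H_1Q)$, so that
$H_1T\ll dX/Q$. The support of $W$ has measure $O(1/T)$. Each derivative $\partial_x$
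costs $O(T)$. Each derivative $\partial_x+\partial_y$ costs only $O(1)$, because it acts
on $\Psi_1(z)$ as $z\,d/dz$. Hence
\[
\widehat W(u,-v)\ll T^{-1}(1+|u|/T)^{-4}(1+|u-v|)^{-18}.
\]
By Fourier inversion, \eqref{eq:Cbound} and \eqref{eq:Gmean}, each piece of
\eqref{eq:switched} is
\[
\ll\LL^8(abd)^\eta\sum_{h<2H_1}\frac1T\int_{-\infty}^\infty\frac{\mathcal G(ah,u)}{(1+|u|/T)^4}\,du
\ll\LL^C(abd)^\eta\Big(\frac{adX}Q+Y\Big).
\]
The total contribution to \eqref{eq:split} is $\ll\LL^CE^\eta(EX+QY)\ll Q^2\LL^{-A}$.
This proves Proposition~\ref{prop:ALS}.\qed

\section{Evaluating the accessible ranges}

\begin{prop}\label{prop:access}
Let $0<\eps<1$ and $\ell=\LL^\eps$. Let $\Phi$ be smooth on $\R^8$ and supported in
$|y|\ll\LL$, with $\partial^\alpha\Phi\ll_\alpha\LL^{28}\ell^{-|\alpha|}$. Suppose that
at every point of its support the four largest coordinates have sum at least $\ell$,
and the four smallest have sum at most $-\ell$. Then
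\[
\E_t[D\Phi]\ll Q^2\tf^C\LL^{-A}.
\]
\end{prop}

\begin{proof}
Since $A$ is arbitrary, we may divide by $\LL^{28}$ and use a partition of unity with
$\LL^{O(1)}$ terms. So assume that $\Phi$ is a bump of scale $\ell$ supported in
$\|y-y^0\|_\infty\le\ell/20$, where $y^0$ satisfies the hypothesis on the coordinates.
Let $I$ index the four smallest coordinates of $y^0$. Apply Lemma~\ref{lem:expand} to
$D\Phi$ with $\nu=\nu^I$ and $J$ large. The error is acceptable, and the root number
disappears because $\Sigma\nu=0$.

Let $D_I$ and $D_{I^c}$ be the operators $D$ in the two groups of four variables. Their
product divides $D$, so $(D\Phi)^\nu=D_ID_{I^c}\Theta$. Here $\tf^{-C}\Theta$ is a bump of
scale $\ell$ supported in the same cube as $\Phi$.

Put $x_j=\frac12\log q+\nu_jy_j$, so that $y=y(\mathbf n)$ corresponds to
$x=\log\mathbf n$, and put $x_j^0=\frac12\LL+\nu_jy_j^0$. The operators $D_I$ and $D_{I^c}$
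have even order, so they have the same form in $x$ as in $y$. For $Q\le q\le2Q$ we have
$\omega(16(x-x^0)/\ell)=1$ on the support of $\Theta$. Insert this factor and apply
Fourier inversion to $\Theta$. The sum in Lemma~\ref{lem:expand} becomes
\[
\int_{\R^8}\widehat\Theta(\beta)q^{i\nu\cdot\beta/2}S_{f_1}(\chi)\overline{S_{f_2}(\chi)}\,d\beta,
\qquad f_1(x)=\omega\Big(\frac{16(x-x_I^0)}\ell\Big)e^{-i(t+\beta_I)\cdot x},
\]
where $f_2$ is defined in the same way with $I^c$ in place of $I$.

On both supports $\Sigma x\le2\LL-\ell/2$. Since $y_i^0\le y_j^0$ for $i\in I$ and
$j\in I^c$, we may take $Y_1Y_2\le Qe^{\ell/4}$. So Proposition~\ref{prop:ALS} applies,
with $\eps/2$ in place of $\eps$ and with $\Psi_0(v)=\Psi(v)v^{i\nu\cdot\beta/2}$.
Normalizing the derivatives costs $(\tf+|\beta|)^{120}$, which is harmless by the decay
of $\widehat\Theta$. Undoing the Fourier inversion, we find
$\av{Z_t[D\Phi]}=\av{\mathcal D_q}+O(Q^2\tf^C\LL^{-A})$, where
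\[
\mathcal D_q=\sum_{(n,q)=1}\frac1n\sum_{\prod_In_j=\prod_{I^c}n_j=n}(D\Phi)^\nu(y(\mathbf n))
=\int\widehat\Phi(\xi)p(\xi)q^{i\nu\cdot\xi/2}\Delta(\xi)\mathcal Z_q(i\xi_I,-i\xi_{I^c})\,d\xi .
\]
The integral is initially on the lines $\tIm\xi_j=-\nu_j$. As $\Delta$ cancels the poles
of $\mathcal Z_q$, it may be moved to $\R^8$. Replacing $p(\xi)$ by $\gamma_\nu(t+\xi)$
then gives $\mathcal D_q=\mathcal K_I[\Phi]+O(\LL\,\tf^C\ell^{-J})$.

Finally let $I'\ne I$, and choose $i\in I\setminus I'$ and $j\in I'\setminus I$. At the
point $-\frac12\nu^{I'}\log q$ we have $y_i-y_j=\log q$, while $y_i-y_j\le\ell/10$ on the
support of $\Phi$. So $\mathcal K_{I'}[\Phi]$ is negligible by Lemma~\ref{lem:K}.
\end{proof}

\section{Short intervals: proof of Theorem \ref{thm:window}}

For $\Phi\in C_c^\infty(\R^8)$ write $\Phi^{(R)}(y)=R^{28}\Phi(y/R)$, so that
$D\Phi^{(R)}=(D\Phi)(\cdot/R)$.

\begin{lem}\label{lem:box}
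For fixed $\Phi$ and all $R\ge1$, we have $\E_t[D\Phi^{(R)}]\ll Q^2\tf^CR^{16}$.
\end{lem}

\begin{proof}
Lemma~\ref{lem:K} handles the part coming from $\mathcal P_t$. For the other part take
$I=\{1,2,3,4\}$ and write $D\Phi=D_ID_{I^c}\Theta$. By Fourier inversion,
\[
\Theta(y)=\int\widehat\Theta(\beta)f_{\beta_I}(y_I)f_{\beta_{I^c}}(y_{I^c})\,d\beta,
\qquad f_\beta(x)=\omega(x/C)e^{-i\beta\cdot x}.
\]
Since $(Df_\beta)(\cdot/R)=R^6D(f_\beta(\cdot/R))$, Proposition~\ref{prop:L2} gives
\[
\av{|Z_t[(Df_\beta)(\cdot/R)]|^2}\ll Q^2\tf^CR^{12+4}(1+|\beta|)^C .
\]
The Cauchy--Schwarz inequality completes the proof.
\end{proof}

We may assume $\eps<1$. Let $\ell=\max(1/H,8\LL^{\eps/16})$, and let $R_*$ be the first
of $\ell,2\ell,4\ell,\dots$ which is at least $\LL$. Put
\begin{gather*}
\Phi_0(y)=\frac{\Delta(y)\omega(y)}{c_8},\qquad
\Phi_1(y)=\frac{\Delta(y)(\omega(y)-\omega(2y))}{c_8},\\
\Phi_2(y)=\Phi_1(y)\omega(16\Sigma y),\qquad \Phi_3=\Phi_1-\Phi_2 .
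\end{gather*}
Then $D\Phi_0=1$ on $[-1,1]^8$, and $\Phi_0^{(R)}-\Phi_0^{(R/2)}=\Phi_1^{(R)}$.

As $R\to\infty$ we have $\mathcal P_t[D\Phi_0^{(R)}]\to P_q(t)$. For $R\ge2\LL$,
Lemma~\ref{lem:K} gives $\mathcal P_t[D\Phi_1^{(R)}]\ll\tf^CR^{-A}$. Combining these
facts with Lemma~\ref{lem:trunc}(ii), we obtain
\begin{equation}\label{eq:dyadic}
\M(t)-\av{P_q(t)}=\E_t[D\Phi_0^{(\ell)}]
+\sum_{\substack{R=2^j\ell\\ \ell<R\le R_*}}\big(\E_t[D\Phi_2^{(R)}]+\E_t[D\Phi_3^{(R)}]\big)+O(Q^2\tf^C).
\end{equation}
The first term on the right is $O(Q^2\tf^C\ell^{16})$ by Lemma~\ref{lem:box}.

At a point $y$ in the support of $\Phi_2^{(R)}$, let $a$ and $b$ be the sums of the four
largest and the four smallest coordinates. Then $|a+b|\le R/8$, and
\[
a-b\ge\max_jy_j-\min_jy_j\ge\|y\|_\infty-|\Sigma y|/8\ge31R/64 .
\]
So $a\ge R/8$ and $b\le-R/8$. By Proposition~\ref{prop:access}, the terms with $\Phi_2$
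contribute $O(Q^2\tf^C)$ in total.

For $\Phi_3$ we use the average over $t$. Translating $\xi$ in the definitions shows that
$\frac d{dt}\E_t[\Phi]=\E_t[-i(\Sigma y)\Phi]$. Since $|\Sigma y|\ge1/16$ on the support of
$\Phi_3$, the function $\Phi_4=(-i\Sigma y)^{-17}\Phi_3$ is smooth, and
\[
\E_t[D\Phi_3^{(R)}]=R^{-17}\frac{d^{17}}{dt^{17}}\E_t[D\Phi_4^{(R)}].
\]
Integrate against $H^{-1}w((t-t_0)/H)$. After seventeen partial integrations,
Lemma~\ref{lem:box} bounds the result by $O(Q^2H^{-17}R^{-1})$. The sum over $R$ is
$O(Q^2\ell^{16})$.

The weighted average of \eqref{eq:dyadic} is thus $O(Q^2\ell^{16})$, which is the first
claim. The second follows from the first and \eqref{eq:leading} by approximating
$1_{[0,1]}$ from above and below, since $\M(t)\ge0$.\qed

\section{The central point: proof of Theorem \ref{thm:point}}

Limits in this section are taken along an arbitrary sequence of pairs $(Q,t)$ with
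$Q\to\infty$ and $|t|\le T_0$. Put
\[
\mathcal N=a_4\LL^{16}\av{1/\mathcal B_q}\asymp Q^2\LL^{16},\qquad
\|X\|=\Big(\frac{\av{|X|^2}}{\mathcal N}\Big)^{1/2},\qquad
g_4=\frac{24024}{16!}=\frac1{3456\cdot252000}.
\]
Then $\M_0\sim g_4\mathcal N$. For $f\in C_c^\infty(\R^4)$ let $U(f)=Z_t[(Df)(\cdot/\LL)]$.
Proposition~\ref{prop:L2} gives
\begin{equation}\label{eq:Ubound}
\limsup\|U(f)\|\ll\|f\|_2,
\end{equation}
with an implied constant independent of $f$.

\subsection{An asymptotic isometry}
Let
\[
\Omega=\{z\in\R^4:\tfrac12>z_1>z_2>z_3>z_4>-\tfrac12,\ \Sigma z<0\},\qquad
F=\tfrac1{12}\Delta\cdot1_\Omega .
\]
The $48$ sets $\pm\pi\Omega$, for $\pi\in S_4$, partition the cube $[-\frac12,\frac12]^4$
up to a null set. The integral of $\Delta^2$ over a unit cube is $4!$ times the
$4\times4$ Hilbert determinant, which gives $1/252000$. Therefore
\begin{equation}\label{eq:Fnorm}
2\|F\|_2^2=g_4 .
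\end{equation}

\begin{lem}\label{lem:iso}
Let $f\in C_c^\infty(\Omega)$. Then $\|U(f)\|\to\|f\|_2$. Moreover, with an implied
constant independent of $f$,
\[
\limsup\|Z(t)^4-2\tRe U(f)\|\ll\|f-F\|_2 .
\]
\end{lem}

\begin{proof}
In $U(f)$ use \eqref{eq:Z} with the plus sign in all four factors. Replace
$q^{i\Sigma\xi/2}\prod_j\gamma(t+\xi_j)$ by $Q^{i\Sigma\xi/2}\gamma(t)^4$. These differ by
$O(|\xi|)$, so by \eqref{eq:pointwise} the error has norm $O(\LL^{-1/2})$. Expanding the
Dirichlet series, we are left with $\epsilon_\chi^{-2}q^{2it}\gamma(t)^4\LL^6S_{f_1}(\chi)$,
where $f_1(x)=e^{-it\Sigma x}f(x/\LL-\frac12)$. For some $\delta>0$ we have
$\Sigma x\le(2-\delta)\LL$ and $x_j\le(1-\delta)\LL$ on the support of $f_1$. The first
claim now follows from Proposition~\ref{prop:ALS} and Lemma~\ref{lem:cauchy}(ii).

Put $f^*(z)=\overline{f(-z)}$. Since $Z$ is real and $D$ has even order,
$\overline{U(f)}=U(f^*)$. Also $U(f\circ\pi)=\operatorname{sgn}(\pi)U(f)$. Hence
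\[
2\tRe U(f)=U(f^\sharp),\qquad
f^\sharp:=\frac1{24}\sum_{\pi\in S_4}\operatorname{sgn}(\pi)(f+f^*)\circ\pi .
\]
As $c_4=288$, Lemma~\ref{lem:trunc}(ii) gives $\|Z(t)^4-U(\omega\Delta/288)\|\to0$. So it
remains to bound $\|U(h)\|$ for $h=\omega\Delta/288-f^\sharp$.

Almost everywhere on $[-\frac12,\frac12]^4$ we have $h=(F-f)^\sharp$. For small $\delta>0$,
split $h=h_1+h_2$ with a smooth cutoff, so that $h_1$ is supported in
$\|z\|_\infty\le\frac12+2\delta$ and $h_2$ vanishes for $\|z\|_\infty\le\frac12+\delta$.
Then $\|h_1\|_2\ll\|f-F\|_2+\delta^{1/2}$, and $\|U(h_2)\|\to0$ by
Lemma~\ref{lem:trunc}(i). Apply \eqref{eq:Ubound} to $h_1$ and let $\delta\to0$.
\end{proof}

By the first claim and a diagonal argument over a countable dense set, we may pass to a
subsequence along which
\[
B(f,g):=\lim\av{U(f)U(g)}/\mathcal N
\]
exists for all $f,g\in C_c^\infty(\Omega)$. It extends to a bilinear form on $L^2(\Omega)$ with
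\begin{equation}\label{eq:contraction}
|B(f,g)|\le\|f\|_2\|g\|_2 .
\end{equation}
We have $\|2\tRe U(f)\|^2\to2\|f\|_2^2+2\tRe B(f,f)$. Letting $f\to F$ and using
Lemma~\ref{lem:iso} and \eqref{eq:Fnorm}, we get
\begin{equation}\label{eq:limit}
\frac{\M(t)}{\M_0}\to1+\frac{2\tRe B(F,F)}{g_4}.
\end{equation}

\subsection{The form $B$ is triangular}
Write $s(z)=z_1+z_2$.

\begin{lem}\label{lem:triangular}
Let $f,g\in C_c^\infty(\Omega)$. If $s(z)+s(z')>0$ for all $z\in\operatorname{supp}f$ and
$z'\in\operatorname{supp}g$, then $B(f,g)=0$.
\end{lem}

\begin{proof}
We have $U(f)U(g)=Z_t[\Theta(\cdot/\LL)]$, where $\Theta(y)=(Df)(z)(Dg)(z')$ and the
variables are listed as $y=(z_1,z_2,z_1',z_2',z_3,z_4,z_3',z_4')$. For some $\delta>0$,
the support of $\Theta$ lies in the set
\begin{equation}\label{eq:cone}
y_1+y_2+y_3+y_4\ge\delta,\qquad \Sigma y\le-\delta .
\end{equation}
We invert $D$ without leaving this set. With $e_j$ the standard basis vectors, put
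\[
\Theta_1(y)=\int_{[0,\infty)^{28}}\Theta\Big(y-\sum_{i<j}u_{ij}(e_i-e_j)\Big)du .
\]
The linear form $\sum_kky_k$ is negative at every $e_i-e_j$ with $i<j$. So for bounded $y$
only bounded $u$ contribute. Thus $\Theta_1$ is smooth and $D\Theta_1=\Theta$. Adding a
positive multiple of $e_i-e_j$ preserves \eqref{eq:cone}, so $\Theta_1$ is also supported
in that set.

Let $\Phi=\omega\Theta_1$. Then $D\Phi-\Theta$ vanishes on $[-1,1]^8$, and
Lemma~\ref{lem:trunc}(i) gives
\[
\av{U(f)U(g)}=\av{Z_t[D\Phi^{(\LL)}]}+O(Q^2).
\]
On the support of $\Phi^{(\LL)}$ the first four coordinates have sum at least $\delta\LL$,
and the last four have sum at most $-\delta\LL$. By Proposition~\ref{prop:access} we may
replace $Z_t$ by $\mathcal P_t$. The points $-\frac12\nu^I\log q$ have $\Sigma y=0$, so none
of them lies in the support. Lemma~\ref{lem:K} now gives
$\av{U(f)U(g)}\ll Q^2=o(\mathcal N)$.
\end{proof}

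\begin{lem}\label{lem:max}
We have $|B(F,F)|\le\int_\Omega F(z)^2e^{-16s(z)}dz$.
\end{lem}

\begin{proof}
Let $\delta>0$, and let $F_j$ be the restriction of $F$ to $j\delta<s(z)<(j+1)\delta$. Only
finitely many $F_j$ are non-zero. By Lemma~\ref{lem:triangular} and continuity,
$B(F_j,F_k)=0$ when $j+k\ge0$. So if $F_\zeta=\sum_j\zeta^{-j}F_j$, then
$B(F_\zeta,F_\zeta)$ is a polynomial in $\zeta$. The maximum principle and
\eqref{eq:contraction} give
\[
|B(F,F)|\le\max_{|\zeta|=e^{8\delta}}\|F_\zeta\|_2^2
=\sum_je^{-16j\delta}\|F_j\|_2^2\le e^{16\delta}\int_\Omega F(z)^2e^{-16s(z)}dz .
\]
Now let $\delta\to0$.
\end{proof}

\subsection{Evaluating the constant}
Let $\lambda$ be the measure $252000\,\Delta(x)^2dx$ on $[0,\infty)^4$, which gives mass
$1$ to $[0,1]^4$. Put $m(x)=\max_{i\ne j}(x_i+x_j)$ and $\kappa=\lambda\{m\le1\}$. By
homogeneity, $\lambda\{m\le v\}=\kappa v^{16}$. Substitute $x=z+\frac12$ in
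Lemma~\ref{lem:max}, and enlarge the domain to all $x_1>x_2>x_3>x_4>0$. This gives
\begin{equation}\label{eq:final}
\frac{|B(F,F)|}{g_4}\le\int e^{16(1-m(x))}d\lambda(x)
=\kappa\cdot16!\Big(\frac e{16}\Big)^{16}\le\kappa\sqrt{32\pi}\,e^{1/192}<10.08\,\kappa .
\end{equation}

It remains to compute $\kappa$. Expand $\Delta$ as a determinant of the Legendre
polynomials $p_j$, shifted to $[0,1]$. Orthogonality gives, for all real $x_1$,
\[
252000\int_{[0,1]^3}\Delta(x)^2dx_2\,dx_3\,dx_4=\tfrac14k(2x_1-1),
\]
where
\[
k(u)=\sum_{j=0}^3(2j+1)p_j(u)^2=\tfrac14(175u^6-165u^4+45u^2+9).
\]
The set $\{m\le1\}$ consists of the cube $[0,\frac12]^4$ and four congruent pieces. In
each piece one coordinate is $1-v/2$, with $0\le v<1$, and the others lie in $[0,v/2]$.
Rescaling by $v/2$, we find
\[
\kappa=2^{-16}\Big(1+\int_0^1v^{15}\,k\Big(1+4\,\frac{1-v}v\Big)dv\Big).
\]
Now
\[
k(1+4r)=16+480r+6720r^2+45440r^3+157440r^4+268800r^5+179200r^6,
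\]
and $\int_0^1v^{15-j}(1-v)^jdv=1/\big(16\binom{15}j\big)$. Therefore
\[
\kappa=2^{-16}\Big(1+1+2+4+\frac{568}{91}+\frac{656}{91}+\frac{800}{143}+\frac{320}{143}\Big)
=\frac{229}{512512}.
\]

By \eqref{eq:limit} and \eqref{eq:final}, every sequence of pairs $(Q,t)$ with
$Q\to\infty$ and $|t|\le T_0$ has a subsequence along which
\[
\lim\Big|\frac{\M(t)}{\M_0}-1\Big|\le20.16\,\kappa<0.00901<\frac1{110}.
\]
This proves Theorem~\ref{thm:point}.\qed

\begin{thebibliography}{99}

\bibitem{BT} S. Baluyot and C. L. Turnage-Butterbaugh, \emph{Twisted $2k$th moments of
primitive Dirichlet $L$-functions: beyond the diagonal}, arXiv:2205.00641.

\bibitem{BG} D. Bump and A. Gamburd, \emph{On the averages of characteristic polynomials
from classical groups}, Comm. Math. Phys. \textbf{265} (2006), 227--274.

\bibitem{CL} V. Chandee and X. Li, \emph{The eighth moment of Dirichlet $L$-functions},
Adv. Math. \textbf{259} (2014), 339--375.

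\bibitem{CLMR} V. Chandee, X. Li, K. Matom\"aki and M. Radziwi{\l\l}, \emph{The eighth
moment of Dirichlet $L$-functions II}, arXiv:2307.13194.

\bibitem{CLMR6} V. Chandee, X. Li, K. Matom\"aki and M. Radziwi{\l\l}, \emph{The sixth
moment of Dirichlet $L$-functions at the central point}, arXiv:2409.01457.

\bibitem{ChenLin} Z. Chen and Y. Lin, \emph{The second moment of twisted modular
$L$-functions and Dirichlet $L$-functions at the central point}, arXiv:2608.25812.

\bibitem{CFKRS} J. B. Conrey, D. W. Farmer, J. P. Keating, M. O. Rubinstein and
N. C. Snaith, \emph{Integral moments of $L$-functions}, Proc. London Math. Soc.
\textbf{91} (2005), 33--104.

\bibitem{CIS} J. B. Conrey, H. Iwaniec and K. Soundararajan, \emph{The sixth power moment
of Dirichlet $L$-functions}, Geom. Funct. Anal. \textbf{22} (2012), 1257--1288.

\bibitem{Huxley} M. N. Huxley, \emph{The large sieve inequality for algebraic number
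fields II}, Proc. London Math. Soc. \textbf{21} (1970), 108--128.

\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic Number Theory}, Amer. Math. Soc.
Colloq. Publ. \textbf{53}, 2004.

\bibitem{KRRR} J. P. Keating, B. Rodgers, E. Roditty-Gershon and Z. Rudnick, \emph{Sums of
divisor functions in $\mathbb F_q[t]$ and matrix integrals}, Math. Z. \textbf{288} (2018),
167--198.

\bibitem{LLL} J. Li, X. Li and Y. Lin, \emph{Simultaneous non-vanishing of twists of
$\mathrm{GL}_3$ and $\mathrm{GL}_1$ $L$-functions}, arXiv:2610.10661.

\bibitem{Sawin} W. Sawin, \emph{A representation theory approach to integral moments of
$L$-functions over function fields}, Algebra Number Theory \textbf{14} (2020), 867--906.

\bibitem{Young} M. P. Young, \emph{The fourth moment of Dirichlet $L$-functions},
Ann. of Math. \textbf{173} (2011), 1--50.

\end{thebibliography}
\end{document}
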